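\documentclass[12pt, reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\pt}{\mathrm{pt}}
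\newcommand{\vir}{\mathrm{vir}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Borel singularities and BPS invariants of the quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the genus expansion of the Gromov-Witten free energy of the quintic threefold near large volume, summed over all curve classes. We prove that its Borel transform continues meromorphically to a disc whose radius grows like the square of the K\"ahler parameter. The poles are the D2-D0 central charges, and the Stokes jumps are those required of the $\tau$-function of Bridgeland's Riemann-Hilbert problem. The main step is the bound $|n_{g,d}|\leq C^{g+d}(d^2/g)^{2g}$ for the Gopakumar-Vafa invariants in all genera and degrees.
\end{abstract}

\maketitle

\section{Introduction}

Bridgeland \cite{Br1} has attached a Riemann-Hilbert problem to the Donaldson-Thomas (DT) invariants of a Calabi-Yau threefold. In \cite{Br2} he solved it for the resolved conifold, recovered the Gromov-Witten free energy from the asymptotics of the resulting $\tau$-function, and proposed this as a general route to non-perturbative partition functions. The proposal makes a sharp prediction about the perturbative series: the singularities of its Borel transform should be central charges, and the Stokes constants should be DT invariants.

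For a compact threefold the free energy is an infinite sum over curve classes with no known closed form. Here we prove the prediction near large volume, for the charges of sheaves of dimension $\leq 1$, when $X$ is one of the following:
\begin{itemize}
\item[(i)] a smooth quintic in $\bP^4$,
\item[(ii)] a smooth intersection of a quadric and a quartic in $\bP^5$,
\item[(iii)] a double cover of $\bP^3$ branched along a smooth octic.
\end{itemize}
The letter $X$ has this meaning throughout.

\subsection{The BPS structure}

Let $N_{g,d}$ be the Gromov-Witten invariants of $X$, with degree measured by the ample generator of the Picard group. The Gopakumar-Vafa invariants $n_{g,d}$ are defined by
\begin{equation}\label{gv}
\sum_{g\geq 0,\,d\geq 1}N_{g,d}\,\lambda^{2g-2}Q^d=\sum_{g\geq 0,\,d\geq 1}\ \sum_{k\geq 1}\frac{n_{g,d}}{k}\Big(2\sin\frac{k\lambda}{2}\Big)^{2g-2}Q^{kd}.
\end{equation}
They are integers \cite{IP}, and for fixed $d$ only finitely many are nonzero \cite{DIW}.

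A point $v$ of the upper half-plane determines a BPS structure in the sense of \cite{Br1}. The lattice is $\Gamma=\bZ^2$, and for a nonzero class $\gamma=(d,n)$ we put
\[
Z(\gamma)=2\pi i(dv+n),\qquad
\Omega(\gamma)=\begin{cases}n_{0,|d|}&d\neq 0,\\ -\chi(X)&d=0,\end{cases}\qquad
\DT(\gamma)=\sum_{k\mid\gamma}\frac{\Omega(\gamma/k)}{k^2}.
\]
These are the counts of semistable sheaves of dimension $\leq 1$, or D2-D0 states, in the form used in \cite{Br1,Br2}. For the comparison with sheaf theory see \cite[Sections 6.3--6.4]{JS} and \cite{To}. We take the formulae above as definitions, so no proof below depends on that comparison.

\subsection{The Borel transform}

Following \cite{Br2} we write the string coupling as $\lambda=2\pi t$. The free energy and its Borel transform are
\[
\cF(v,t)=\sum_{g\geq 2}F_g(v)(2\pi t)^{2g-2},\qquad
\cB(v,\xi)=\sum_{g\geq 2}(2\pi)^{2g-2}F_g(v)\frac{\xi^{2g-3}}{(2g-3)!},
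\]
where $F_g(v)=\sum_{d\geq 0}N_{g,d}\,e^{2\pi i dv}$. Our main result is the following.

\begin{thm}\label{main}
There is a constant $c>0$ with the following property. If $\Im v$ is sufficiently large, then all the series $F_g(v)$ converge, and $\cB(v,\xi)$ converges near $\xi=0$ and extends meromorphically to the disc
\[|\xi|<c\,(\Im v)^2.\]
Its poles in this disc are exactly the points $Z(\gamma)$ with $\DT(\gamma)\neq 0$, and near such a point
\begin{equation}\label{pole}
\cB(v,\xi)=\frac{\DT(\gamma)}{4\pi^2}\bigg(\frac{Z(\gamma)}{(\xi-Z(\gamma))^2}-\frac{1}{\xi-Z(\gamma)}\bigg)+O(1).
\end{equation}
\end{thm}

Since $Z(\gamma)$ is linear in $v$, every given D2-D0 charge enters the disc as $v\to i\infty$.

\begin{remark}
Central charges of sheaves supported on divisors have size $(\Im v)^2$ and are expected to be singularities too. So the order of the radius should be optimal. We do not prove this, and we make no claim about continuation beyond the disc or about Borel summability.
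\end{remark}

\subsection{The $\tau$-function}

Fix $R<c(\Im v)^2$. For a ray $\ell\subset\bC^*$ containing no pole of modulus $\leq R$, put
\[\cF_\ell(v,t)=\int_{\ell\cap\{|\xi|\leq R\}}e^{-\xi/t}\,\cB(v,\xi)\,d\xi.\]
By Watson's lemma this function has asymptotic expansion $\cF(v,t)$ in closed subsectors of the half-plane centered on $\ell$.

\begin{cor}\label{jump}
Let $\ell_1,\ell_2$ bound a sector $\Delta$ of angle $\theta<\pi/2$, in clockwise order. Suppose that no pole lies on the boundary of $\Delta_R=\Delta\cap\{|\xi|\leq R\}$. Then for $t\in\Delta$
\[
\cF_{\ell_2}-\cF_{\ell_1}=\frac{1}{2\pi i}\sum_{Z(\gamma)\in\Delta_R}\DT(\gamma)\Big(1+\frac{Z(\gamma)}{t}\Big)e^{-Z(\gamma)/t}+O\big(e^{-R\cos\theta/|t|}\big).
\]
\end{cor}

These are the jumps prescribed for $\log\tau$. Indeed, let $\Phi$ be the component of a solution to the doubled Riemann-Hilbert problem which is dual to the class $(1,0)$. Across $\Delta$ the function $\log\Phi$ jumps by $\sum d\cdot\DT(\gamma)e^{-Z(\gamma)/t}$. The equation $\partial_t\log\Phi=-\partial_v\log\tau$ of \cite[Section 5.3]{Br2} matches this, term by term, with the sum in Corollary \ref{jump}.

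\subsection{Growth of Gopakumar-Vafa invariants}

For a single term of \eqref{gv} the poles \eqref{pole} are easy to find. The difficulty is the sum over $d$. When $v$ is fixed and $g\to\infty$, degrees proportional to $g$ contribute, and they could create or cancel singularities. A Gevrey bound $|N_{g,d}|\leq C^{g+d}(2g)!$ would give convergence of $\cB$ in a small disc, but would not locate any singularity. We prove a bound which is stronger by a factor $(d/g)^{4g}$.

\begin{thm}\label{growth}
There is a constant $C>0$ such that for all $d,g\geq 1$
\[|n_{0,d}|\leq C^d,\qquad |n_{g,d}|\leq C^{g+d}\Big(\frac{d^2}{g}\Big)^{2g}.\]
\end{thm}

The proof never estimates a Hodge integral on its own, since this would lose the necessary cancellations. Instead we sum over all genera in a fixed degree $d$, and bound the result by $\exp(Cd+Cd^2|\lambda|)$ for complex $\lambda$. We call a generating function with such a bound tame.

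In Section \ref{tame} we show that tameness is preserved by gluing and by certain flows on Fock space. We then establish it for some local curves (Section \ref{local}), for descendants of lines and points in $\bP^3$ (Section \ref{proj}), and for $\bP^3$ relative to a quartic surface (Section \ref{kthree}). Section \ref{cy} reaches $X$ by blow-ups, conifold transitions and a Tyurin degeneration. Theorem \ref{main} is deduced in Section \ref{borel}.

\subsection{Earlier work}

The Borel transform of the conifold free energy was computed by Pasquetti and Schiappa \cite{PS}. It was related to the Riemann-Hilbert problem by Alim, Saha, Teschner and Tulli \cite{ASTT}. Bridgeland and Tulli \cite{BT} treated the fibre classes of elliptic threefolds, and Koseki \cite{Ko} has studied the Riemann-Hilbert problem for flopping contractions. In all these cases the invariants are known explicitly.

For compact threefolds the poles \eqref{pole} were predicted by Gu, Kashani-Poor, Klemm and Mari\~no \cite{GKKM}, from a termwise analysis of \eqref{gv} and from numerical evidence. The general conjecture is developed in \cite{DK} and surveyed in \cite{Gu}, and the growth of the $n_{g,d}$ is studied numerically in \cite{AKP}. For the quintic, convergence of each $F_g$ follows from \cite{CGL}, which gives no control as $g\to\infty$. For other recent bounds on Gromov-Witten invariants see \cite{Ir,Mc}.

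Our geometric strategy is a quantitative variant of the degeneration scheme of Maulik and Pandharipande \cite{MP}, arranged so that relative invariants are recovered from absolute ones only along a K3 surface. The Tyurin degenerations are those discussed in \cite{DHT}. Extracting a vertex from a simple relative geometry, as in Section \ref{equal}, is an idea of \cite{MOOP,KOO}. The operators in Section \ref{kthree} are counterparts of Lehn's operators \cite{Le} and of the Looijenga-Lunts-Verbitsky algebra \cite{LL,Ob}.

\section{Tame potentials}\label{tame}

This section contains no geometry. We define the estimate which is propagated through the paper, and prove two lemmas about it. The letter $C$ denotes a constant which may change from line to line.

\subsection{Definition}

Put
\[\Xi=\{\lambda\in\bC:\lambda^2\in i\bR\},\qquad \cS(z)=\frac{\sinh(z/2)}{z/2}.\]
The set $\Xi$ is a union of four rays and is preserved by $\lambda\mapsto i\lambda$. On $\Xi$ we have $|\cS|\geq 1$, by the product formula, and $\cS'/\cS$ is bounded.

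Suppose given normed spaces $V_k$ for $k\geq 1$, whose elements we call insertions of weight $k$. Curve classes $\beta$ will be effective classes on a projective variety, with $\deg\beta$ measured by an ample class. A \emph{potential} is a formal series without constant term
\[F=\sum_{n,\beta}\frac{Q^\beta}{n!}\langle\phi,\dots,\phi\rangle_{n,\beta},\qquad \phi\in\bigoplus_k V_k,\]
where the correlators $\langle\cdots\rangle_{n,\beta}$ are symmetric multilinear forms with values in $\bC[[\lambda^2]]$. Its partition function is $\exp(\lambda^{-2}F)$.

\begin{defn}
A potential is \emph{tame} if each correlator on $V_{k_1}\times\dots\times V_{k_n}$ extends holomorphically to a neighbourhood of $\Xi$, and for $\lambda\in\Xi$ has norm at most
\[n!\,\exp\big(Cd(1+d|\lambda|)\big),\qquad d=\deg\beta+k_1+\dots+k_n,\]
with $C$ independent of the correlator. We call $d$ the weight of the correlator.
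\end{defn}

The choice of ample class does not matter. Usually the $V_k$ have bases of bounded size, and we refer to the co-ordinates as variables. There are then at most $C^d$ ordered monomials of weight $d$, so tameness says that the coefficient of each monomial is at most $\exp(Cd(1+d|\lambda|))$. A potential independent of $\lambda$ is tame exactly when it converges absolutely on a polydisc where the variables of weight $k$ have modulus $\leq\rho^k$, for some $\rho>0$. We then call it \emph{convergent}.

\subsection{Gluing}

Let $F(\phi,x)$ be a potential with a second set of insertions $x\in\bigoplus W_k$. Let $a(\phi)$ and $P(\phi)$ be potentials with values in $\bigoplus W_k$ and $\bigoplus W_k\otimes W_l$. In defining tameness for these we include $k$ and $l$ in the weight, and use the projective tensor norm. Define $F'$ by
\[
\exp(\lambda^{-2}F')=\exp\Big(\tfrac12\lambda^2P(\partial_x,\partial_x)\Big)\exp(\lambda^{-2}F)\Big|_{x=a}.
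\]
By Wick's theorem $F'$ is a sum over connected graphs, in which a graph with first Betti number $g$ carries a factor $\lambda^{2g}$.

\begin{lemma}\label{glue}
Suppose that $F$, $a$ and $P$ are tame. Suppose also that, in every graph contributing to a correlator of weight $d$, the internal insertions and the curve classes have total weight at most $Cd$. Then $F'$ is tame.
\end{lemma}

\begin{proof}
Regard the terms of $a$ and $P$ as vertices as well. The weights of the vertices of a graph sum to at most $Cd$. Its contribution is therefore at most $|\lambda|^{2g}\exp(Cd(1+d|\lambda|))$ times the product of the factorials of the valences, divided by the number of automorphisms. The factorials count orderings of the slots at each vertex. So it suffices to count rooted graphs equipped with such orderings.

Such a graph is determined by a plane spanning tree with some unmatched slots, by the weights and curve classes, by a labelling of the $n$ external legs, and by a pairing of the remaining $2g$ slots. The number of choices is at most $C^d\cdot C^d\cdot n!\cdot(Cd)^g$. Finally $g\leq Cd$, and
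\[\sum_{g\leq Cd}(Cd|\lambda|^2)^g\leq C^d\big(1+d^{1/2}|\lambda|\big)^{Cd}\leq\exp\big(Cd(1+d|\lambda|)\big).\qedhere\]
\end{proof}

\subsection{Flows on Fock space}

Let $A$ be a finite-dimensional vector space with a non-degenerate symmetric pairing. Its Fock space is the polynomial ring in symbols $u_k(\alpha)$, for $k\geq 1$, which are linear in $\alpha\in A$. Let $u_{-k}(\alpha)$ be the derivation with
\[u_{-k}(\alpha)\cdot u_l(\alpha')=\lambda^2k\,\delta_{kl}\,(\alpha,\alpha').\]
We only consider operators whose normally ordered terms $:\!u_{k_1}\cdots u_{k_\ell}\!:$ have total momentum $\sum k_i=0$. We give $u_{\pm k}$ weight $k$, and call an operator tame if its normally ordered symbol is the partition function of a tame potential. By Lemma \ref{glue}, tame operators are closed under composition and preserve partition functions of tame potentials.

Consider a Hamiltonian $H(\sigma)=H_0+\sum_{a\geq 1}H_a$ depending continuously on $\sigma\in[0,1]$. For $a\geq 1$ we suppose that $H_a$ is linear in an insertion of weight $a$. We write
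\begin{equation}\label{ham}
H_a=\lambda^{-2}\sum_{\ell\geq 2}\frac{1}{\ell!}\sum_{k_1+\dots+k_\ell=0}h_a(k_1,\dots,k_\ell):\!u_{k_1}\cdots u_{k_\ell}\!:\,,
\end{equation}
where the coefficients $h_a\in A^{\otimes\ell}$ are even holomorphic functions of $\lambda$ near $\Xi$.

\begin{lemma}\label{flow}
Suppose that the following hold for $\lambda\in\Xi$ and insertions of norm at most one.
\begin{itemize}
\item[(i)] For $a\geq 1$ we have $|h_a|\leq(Ca)^\ell\exp\big(Ca(1+|\lambda|\sum|k_i|)\big)$.
\item[(ii)] $H_0$ has only cubic terms, with $|h_0|\leq C$, and quadratic terms, with $|h_0(k,-k)|\leq C|k\lambda|$.
\end{itemize}
Then the time-ordered exponential of $H$ over $[0,1]$ is tame, and so is its inverse.
\end{lemma}

\begin{proof}
The inverse is the flow of $-H(1-\sigma)$, so we only treat the flow itself. Its potential is a sum over connected diagrams with vertices $1,\dots,n$, integrated over a simplex of volume $1/n!$. A vertex $p$ has a weight $a_p\geq 0$ and $\ell_p$ ordered slots, and contributes $h_{a_p}/\ell_p!$. An edge $e$ runs from an earlier vertex to a later one, has a momentum $k_e>0$, and contributes $k_e$. A diagram with $g$ loops carries $\lambda^{2g}$.

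Fix the weight $d$, which is the sum of the $a_p$ and of the absolute values of the external momenta. By conservation of momentum, the edges crossing any given time have total momentum at most $d$, and the slots of any vertex have $\sum|k_i|\leq 2d$. Put $\Lambda=1+d|\lambda|$. The product of the exponentials in (i) is then at most $e^{Cd\Lambda}$.

Choose a rooted spanning tree in each diagram. The \emph{type} of the diagram records the root, the numbers $a_p$ and $\ell_p$, and the external momenta. For each slot it also records a basis element of $A$, whether the slot is external, incoming or outgoing, whether it lies on the tree, and if so whether it leads towards the root. For given $\ell_p$ there are at most $C^{d+\sum\ell_p}$ types. We claim that, summing over the diagrams of one type,
\begin{equation}\label{count}
\sum\ \prod_e k_e\ \leq\ C^{d+\sum\ell_p}\,d^{\,n-1+2g}.
\end{equation}

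Give an edge the price $w_e=1$ if it is a tree edge whose later end is nearer the root, and $w_e=1+d/k_e^2$ otherwise. At each vertex multiply by the prices of the outgoing edges and divide by those of the incoming edges. This does not change the total. Now build the diagram in time order. For each incoming slot we choose one of the edges currently open, with weight $k_e$, and this gives a factor at most $d$.

Next consider a vertex other than the root, with $r$ outgoing edges, and let $j$ be the sum of the absolute values of its external momenta. We show that the sum of its price ratio over the outgoing momenta is at most $C^{\ell_p}(1+j)^2d^{r-1}$. One outgoing momentum is determined by the others, and $\sum_{k\leq d}(1+d/k^2)\leq 3d$. Let $e$ be the edge leading towards the root. There are three cases.
\begin{itemize}
\item[(a)] If $e$ is outgoing, it has price $1$, and we take its momentum to be the determined one.
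\item[(b)] If $e$ is incoming and $r=0$, then $k_e\leq j$, so $1/w_e\leq j^2/d$.
\item[(c)] If $e$ is incoming and $r>0$, the largest outgoing momentum is at least $k_e/(r(1+j))$. Its price is thus at most $r^2(1+j)^2w_e$, and we take this momentum to be the determined one.
\end{itemize}
In each case the bound follows. The root contributes at most $(3d)^r$. There are $n-1+g$ edges, and the product of the factors $(1+j)^2$ is at most $e^{2d}$. This proves \eqref{count}.

Since $2g\leq 2+\sum(\ell_p-2)$, we have $(d|\lambda|)^{2g}\leq\Lambda^2\prod_p\Lambda^{\ell_p-2}$. After summing over $\ell_p$, a vertex of weight $a\geq 1$ contributes at most $\sum_\ell(Ca\Lambda)^\ell/\ell!\leq e^{Ca\Lambda}$, and a vertex of weight $0$ contributes at most $C\Lambda$. The total is at most
\[e^{Cd\Lambda}\sum_n\frac{(Cd\Lambda)^n}{n!}\leq e^{2Cd\Lambda},\]
times the number of orderings of the insertions. For fixed $d$ only finitely many coefficients $h_a$ occur, so the expansion converges locally uniformly near $\Xi$ and the correlators are holomorphic there.
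\end{proof}

\section{Local curves}\label{local}

In this section we prove tameness for the vertex terms of the localisation formulae used later.

\subsection{Conventions}

The Gromov-Witten potential of a variety, or of a pair $(Y,D)$, is formed from the connected invariants with labelled marked points and contact points. Genus $g$ is weighted by $\lambda^{2g}$. A contact point of order $k$ carrying a class on $D$ is an insertion of weight $k$. The degeneration formula \cite{LR,Li} and the localisation formula \cite{GP} are then graph sums as in Lemma \ref{glue}.

A theory relative to two copies of $D$ defines an operator on the Fock space of $H^*(D)$. Contact points on the two sides correspond to $u_k$ and $u_{-k}$, trivial cylinders give the identity, and gluing is composition. For a threefold, the virtual dimension with $\ell$ contact points and no markings is $\ell-(K_Y+D)\cdot\beta$.

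Given line bundles $N_1,N_2$ on $\bP^1$ with nonzero equivariant weights, the \emph{local curve} has correlators
\[
\sum_g\lambda^{2g}\int_{[\Mbar_{g,n}(\bP^1,m)]^{\vir}}e\big(-R\pi_*f^*(N_1\oplus N_2)\big)\prod_i\phi_i(\psi_i),\qquad\phi_i\in H^*(\bP^1)[[\psi]].
\]
Let $\omega$ be the point class. The \emph{legs} of weight $k$ and sign $\pm$ are the insertions
\[\alpha\cdot(\pm 1/k-\psi)^{-j},\qquad\alpha\in\{1,\omega\},\quad j\in\{1,2\}.\]

We shall use two results of Bryan and Pandharipande \cite[Sections 6--7]{BP}.
\begin{itemize}
\item[(BP1)] For $\cO(-1)\oplus\cO$ relative to one point, the connected invariants vanish unless there is a single contact point. If this has order $k$, the invariant is $\pm k^{-2}\cS(ik\lambda)^{-1}$ divided by the weight of $\cO$.
\item[(BP2)] For $\cO(n)\oplus\cO(-n)$ with weights $(1,-1)$ relative to two points, the operator multiplies each Schur function by $\exp(\pm in\lambda\kappa)$, where $\kappa$ is the sum of the contents, up to a sign depending on the degree.
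\end{itemize}

\subsection{The stationary theory of $\bP^1$}

Let $\cE_a$ be the space of entire functions
\[f(x)=\sum_{j=0}^a\int_{-a}^a x^je^{zx}\,d\mu_j(z),\]
with $\mu_j$ complex measures, normed by the infimum of $\sum|\mu_j|$. Multiplication $\cE_a\times\cE_b\to\cE_{a+b}$ has norm $\leq 1$, and differentiation on $\cE_a$ has norm $\leq 2a$. For $\sigma\in[0,1]$ the map $f\mapsto f(\sigma x+(1-\sigma)x')$ to $\cE_a\otimes\cE_a$ has norm $\leq 1$. Also $|f(x)|\leq\|f\|e^{2a|x|}$.

To a function $f$, taken modulo constants, we associate the insertion $\sum_l f^{(l+1)}(0)\,\tau_l(\omega)$.

\begin{lemma}\label{stat}
Fix $n\in\bZ$. The operator of $\bP^1$ relative to $0$ and $\infty$, with the stationary insertion $f=nx^2/2+\sum_af_a$, is tame in the insertions $f_a\in\cE_a$ of weight $a$.
\end{lemma}

\begin{proof}
By degeneration and the one-point formula of \cite[Section 3]{OP1}, the operator is $\exp(\lambda^{-2}c(f)+H)$. Here $H$ has the form \eqref{ham}, and with $\partial=d/dx$,
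\[
h=\frac{\prod_i\cS(k_i\lambda\partial)}{\cS(\lambda\partial)}f^{(\ell-1)}\Big|_{x=0},\qquad c(f)=\frac{\cS(\lambda\partial)^{-1}-1}{\partial}f\Big|_{x=0}.
\]
The operator $\cS(k\lambda\partial)$ averages over the segment $\lambda\cdot[-k/2,k/2]$, and $\cS(k\lambda\partial)/\cS(\lambda\partial)$ averages over $|k|$ points of it. So $h$ is an average of values of $f^{(\ell-1)}$ at points with $|x|\leq|\lambda|\sum|k_i|/2$. This gives hypothesis (i) of Lemma \ref{flow}. The function $nx^2/2$ contributes only a constant cubic term.

It remains to bound $c(f)$. The function $\varphi(z)=(\cS(z)^{-1}-1)/z$ is bounded within distance $1$ of $\Xi$. For real $z$ and $j\leq a$, Cauchy's estimate gives
\[|c(x^je^{zx})|=|\lambda^{j+1}\varphi^{(j)}(\lambda z)|\leq C(1+a|\lambda|)^{a+1}.\qedhere\]
\end{proof}

The potential of $\bP^1$ relative to one point, with no insertions, consists of the identity map alone, for dimension reasons. Capping off both ends shows that the absolute stationary potential of $\bP^1$ is tame in the same sense.

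\subsection{Opposite weights}

\begin{prop}\label{opp}
Give $N_1,N_2$ the weights $(1,-1)$.
\begin{itemize}
\item[(i)] If $\deg N_1+\deg N_2=-2$, the local curve is tame in the insertions $\omega/(\pm 1/k-\psi)$.
\item[(ii)] If $\deg N_1+\deg N_2=0$, it is tame in all legs together with the insertions $j!\,\psi^j$ and $j!\,\omega\psi^j$, of weight $j+1$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Degenerate $\bP^1$ to a chain on which the bundles have degrees $(-1,0)$, $(n,-n)$, $(0,0)$, $(0,-1)$, and place the insertions on the third component. By Mumford's relation the theory of this component is that of $\bP^1$ with $\lambda$ replaced by $i\lambda$. The insertion $\omega/(\pm 1/k-\psi)$ corresponds to $f=e^{\pm kx}$. By (BP2) the second component acts as the insertion $\pm nx^2/2$, since $\tau_1(\omega)$ acts by the sum of the contents \cite{OP1}. The two ends are tame by (BP1). Now apply Lemmas \ref{stat} and \ref{glue}.

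(ii) Let $n=\deg N_1$. Up to the sign $(-1)^{g-1+nm}$, we are twisting $N_1$ by the multiplicative class $(1+x)^{-1}$ and $N_1^{-1}$ by $(1-x)^{-1}$. In the quantum Riemann-Roch theorem \cite{CG} the two operators cancel term by term, and only the change of dilaton shift remains. So, up to signs and $\lambda\mapsto i\lambda$, the potential is that of $\bP^1$ evaluated at
\[(1-n\omega)\phi(\psi)+n\omega\psi=\sum_l(t^0_l+t^1_l\omega)\psi^l.\]
Put $y(x)=x-\sum t^0_lx^l/l!$ and $f(x)=\sum t^1_lx^{l+1}/(l+1)!$, and write $Z(y,f)$ for the partition function of $\bP^1$.

Call a series in our variables \emph{admissible} if it has no constant term, and the coefficient of each monomial of weight $a$ lies in $\cE_{Ca}$ and has norm at most $C^a$. We use the same word for functions of $(x,x')$, with $\cE_{Ca}\otimes\cE_{Ca}$. Then $y-x$ and $f-nx^2/2$ are admissible. Admissibility is preserved by products, derivatives, primitives and substitution into convergent power series. Since $\sum_r(Ca)^r/r!=e^{Ca}$, Taylor's formula and Lagrange's inversion formula show that it is also preserved under composition with, and inversion of, maps $x+(\text{admissible})$.

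We remove the descendants of $1$ using the Virasoro constraints \cite[Theorem 3]{OP2}. The string equation translates $y$ and $f$ by $x_0=y^{-1}(0)$, and changes the potential by the convergent series $\int_0^{x_0}yf'\,dx$. So we may assume that $y(0)=0$. Define
\[\cH f=-\int_0^1xf'(\sigma x)\log(1-\sigma)\,d\sigma,\qquad P_V(x,x')=\int_0^1V'(\sigma x+(1-\sigma)x')\,d\sigma.\]
Thus $\cH$ multiplies $x^j$ by $1+\frac12+\dots+\frac1j$, and $P_V=(V(x)-V(x'))/(x-x')$. Both operations preserve admissibility. On the locus $y(0)=0$, the constraints $L_k$ with $k\geq 0$ say that, whenever $V(0)=0$, the derivative of $Z$ in the direction
\begin{equation}\label{vir}
\delta y=Vy',\qquad\delta f=Vf'-2\cH(Vy')+2V\cH(y')
\end{equation}
equals $-\lambda^2P_V(\partial_f,\partial_f)Z$. Here $L_k$ corresponds to $V=x^{k+1}$.

Put $\varphi_\sigma=x+\sigma(y^{-1}-x)$ and $V_\sigma=(y^{-1}-x)/\varphi'_\sigma$. Then $y_\sigma=y\circ\varphi_\sigma$ solves the first equation of \eqref{vir}, and joins $y$ to $x$. The second is solved by $(f+h_\sigma)\circ\varphi_\sigma$, where $h_\sigma$ is admissible and independent of $f$. So $Z(y_\sigma,(f+h_\sigma)\circ\varphi_\sigma)$ satisfies a heat equation in $f$ with constant coefficients. Integrating it gives
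\[Z(y,f)=\exp\big(\lambda^2P(\partial,\partial)\big)Z(x,\cdot\,)\Big|_{(f+h_1)\circ y^{-1}},\]
where $P$ is the integral of $P_{V_\sigma}$ composed in each variable with $\varphi_\sigma^{-1}\circ y^{-1}$. Both $P$ and $(f+h_1)\circ y^{-1}-nx^2/2$ are admissible, and $Z(x,\cdot\,)$ is the stationary theory. The result follows from Lemmas \ref{stat} and \ref{glue}.
\end{proof}

\subsection{Equal weights}\label{equal}

For equal weights Mumford's relation is not available. We extract the local curve from a relative theory which is almost trivial.

\begin{prop}\label{eq}
The local curve $\cO\oplus\cO$ with weights $(1,1)$ is tame in the legs of sign $+$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the toric blow-up of $\bC\times\bP^1$ at a fixed point. Its fibre over $0\in\bC$ consists of two $(-1)$-curves meeting at a point $p$, with tangent weights $a,b$ say. The base has weight $a+b$. There are two disjoint invariant sections, with normal weights $-a$ and $-b$. We take $a=1$ and $|b-1|\leq 1/2$. Everything below is holomorphic in $b$, with uniform estimates. Consider $\Sigma\times\bP^1$ relative to the two copies of $D=\bC\times\bP^1$ defined by the sections. Write $m$ for the degree over the factor $\bP^1$.

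\smallskip\noindent\emph{Step 1: the relative potential is tame.}
The moduli space of connected curves with $\ell$ contact points has virtual dimension $\ell+2m$, and maps properly to $\bC\times(\bP^1)^\ell$. So only $m=0$ contributes. The map then factors through $\bC\times\bP^1$, so $\ell\leq 2$. For $\ell=2$ the multiplicity can be computed away from the singular fibre, and gives the trivial cylinders. For $\ell=1$ the curve covers one of the $(-1)$-curves, and (BP1) applies.

\smallskip\noindent\emph{Step 2: the rubber operator and its inverse are tame.}
Let $R$ be the identity plus the operator of disconnected rubber integrals over $D$ with insertion $1/(s-\psi_\infty)$. Here $\psi_\infty$ is the cotangent class of the target at one end, and $s$ is $-a$ or $-b$. Let $W$ be the normally ordered sum of the connected rubber integrals with no insertion.

The connected rubber space has virtual dimension $\ell+2m-1$. Arguing as in Step 1, we find that $W$ has only the following terms.
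\begin{itemize}
\item[(a)] $m=0$ and $\ell=3$. Since $\lambda_g^2=0$ for $g>0$, only genus $0$ contributes. The coefficient is the class of the small diagonal.
\item[(b)] $m=0$ and $\ell=2$. The integral of $\lambda_g\lambda_{g-1}$ over the double ramification cycle of type $(k,-k)$ is $k^{2g}|B_{2g}|/(2g\,(2g)!)$ by \cite[Section 3.3]{JPPZ}. The coefficient is therefore $\log\cS(ik\lambda)$ times the diagonal push-forward of $c_1(D)$.
\item[(c)] $m=1$. The virtual class pushes forward to a multiple of $[\bC\times(\bP^1)^\ell]$. This multiple is the $\lambda_g$ invariant of a floor in $\bP^1\times\bP^1$, which is $\prod_j\cS(ik_j\lambda)$ by Bousseau's vertex formula \cite{Bo}.
\end{itemize}

Let $\chi$ be the grading by $\sum(2g-2+\ell)$, summed over components. It is the total degree in $\lambda$ and the $u_k$. Insert $\tau_1(1)$ or $\tau_0(\omega)$ into a rubber integral, and compare the dilaton or divisor equation with the boundary expression for $\psi_\infty$, as in \cite[Section 1.5]{MP}. This gives
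\begin{equation}\label{rubber}
s\,\chi R=(\chi W)R,\qquad s\,mR=(mW)R+[\hat\omega,R],
\end{equation}
where $\hat\omega$ is the derivation $u_k(\alpha)\mapsto k\,u_k(\omega\alpha)$.

The term of $W$ with $\ell=0$ is the scalar $Q/((a+b)\lambda^2)$. It contributes a tame exponential factor to $R$, and we discard it. Since $\hat\omega$ is locally nilpotent, the second equation of \eqref{rubber} then shows, by induction on $m$, that all terms of $R$ have $\chi\geq 0$. It also shows that the part $R^{(0)}$ with $\chi=0$ is the linear substitution acting on $u_k$ by a $2\times 2$ matrix $\sum_m S_mQ^m$, where
\[\|S_m\|\leq C(1+k/m)^3\|S_{m-1}\|.\]
Hence $\|S_m\|\leq C^{k+m}$. The inverse matrix satisfies a recursion of the same kind. So $R^{(0)}$ and its inverse are tame.

The first equation of \eqref{rubber} now gives $R=UR^{(0)}$, where $U$ is the time-ordered exponential of $s^{-1}\partial_\sigma(\sigma^\chi W)$. Terms (a) and (b) satisfy hypothesis (ii) of Lemma \ref{flow}, because $\cS'/\cS$ is bounded on $\Xi$. Term (c) satisfies hypothesis (i), with $Q$ as an insertion of weight one. This completes Step 2.

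\smallskip\noindent\emph{Step 3: localisation.}
By relative localisation \cite{GV}, the partition function of Step 1 is obtained from that of the local curve $p\times\bP^1$, with insertions
\[\alpha/(a/k-\psi),\qquad\alpha/(b/k-\psi),\]
by three operations. First one adds the unstable genus $0$ terms, which are convergent. Then one rescales the variables by the edge factors. Up to signs and bounded powers of $k$, $a$, $b$ and $a+b$, these are
\[\frac{k^k}{k!\,a^k}\prod_{j=1}^{k-1}\Big(b+\frac{ja}{k}\Big),\]
and the same with $a$ and $b$ exchanged. Their moduli lie between $C^{-k}$ and $C^k$. Finally one applies the rubber operators at the two divisors. Each operation has a tame inverse, so the local curve is tame in these insertions.

The insertion $(1/k-\psi)^{-1}(b/k-\psi)^{-1}$ is $k/(b-1)$ times the difference of the two insertions above. So we also have the tame bound for it on the circle $|b-1|=1/2$. The resulting correlators have no pole at $b=1$, since their Taylor coefficients in $\lambda$ have none. The maximum principle gives the bound at $b=1$.
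\end{proof}

\section{Descendants of projective space}\label{proj}

In this section we prove the following result. The idea is to blow up two points, so that all descendants can be placed on fixed curves with opposite weights.

\begin{prop}\label{p3}
The potential of $\bP^3$ is tame in the insertions $k!\,\tau_k(\mathrm{line})$ and $k!\,\tau_k(\pt)$, of weight $k+1$.
\end{prop}

\subsection{The blow-up}

Let $\bC^*$ act on $\bP^3$ with weights $(0,0,1,1)$. Choose a point on each of the two fixed lines, and let $Y$ be the blow-up of $\bP^3$ at these points.

The invariants in Proposition \ref{p3} equal those of $Y$ in the pulled-back classes. To see this, degenerate both varieties near one of the points, keeping the insertions away from it, as in \cite{HHKQ}. The new component is $\bP^3$, or its blow-up at a point, relative to a plane. A connected curve in it of degree $d$, multiplicity $m\leq d$ and with $\ell\leq d$ contact points has virtual dimension $3d-2m+\ell$. It can contribute only if this is at most $2\ell$, which forces $m=d>0$. The total multiplicity is zero, so no such curve occurs.

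The action on $Y$ is free away from four fixed curves. The strict transforms $L,L'$ of the fixed lines have trivial normal bundles, with weights $(1,1)$ and $(-1,-1)$. Each exceptional plane contains a fixed line, $E$ or $E'$, whose normal bundle is $\cO(1)\oplus\cO(-1)$ with opposite weights.

Let $O$ be the strict transform of the line joining the two points. It meets $E$ and $E'$ and is disjoint from $L$ and $L'$. We lift the line class equivariantly to $[O]+[E]+[E']$, and the point class to a point of $E$. Both lifts vanish on $L$ and $L'$.

We must also choose the lift of $k!\,\psi^k$ with care. Let $\epsilon$ be the equivariant parameter, write $k=4r+i$ with $0\leq i\leq 3$, and put
\[p_k(\psi)=\frac{k!}{r!^4}\,\psi^i\prod_{j=1}^r(j^2\psi^2-\epsilon^2)^2.\]
This is homogeneous and reduces to $k!\,\psi^k$ at $\epsilon=0$. The invariants we want are thus among the equivariant correlators at $\epsilon=1$, and we fix this value from now on. The polynomial $p_k$ has two properties.
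\begin{itemize}
\item[(P1)] The coefficient of $\psi^j$ is at most $C^kk^j\leq(Ce)^kj!$.
\item[(P2)] For every integer $l\neq 0$, both $p_k(1/l)$ and $p_k'(1/l)$ have modulus at most $C^k$. Indeed they vanish if $|l|\leq r$, and otherwise each factor of the product has modulus at most $1$.
\end{itemize}

\subsection{Proof of Proposition \ref{p3}}

Cut a fixed stable map at those nodes whose smoothing has nonzero weight. The pieces are stable maps to the fixed curves, and unbroken chains in the sense of \cite{OP3}. An unbroken chain consists of at most three covers of consecutive orbit closures, all of the same degree $k$. With their ends marked, the chains of a given type form a union $U$ of components of the fixed locus in $\Mbar_{0,2}(Y,\beta)$.

Localisation expresses the potential of $Y$ as a graph sum. The stable vertices are the four local curves. They are tame by Propositions \ref{opp}(ii) and \ref{eq}, together with (P1). The edge defined by $U$ is the push-forward, to the product of the fixed curves $F,F'$ at its ends, of
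\begin{equation}\label{edge}
\frac{e(N_F)\,e(N_{F'})}{e(N_U^{\vir})\,(w-\psi)(w'-\psi')}\cap[U]^{\vir}.
\end{equation}
Here $w,w'$ are the equivariant Chern classes of the tangent lines at the ends. We have $w=(\pm 1+h)/k$, where $h$ is the tautological class on the projectivisation of the relevant weight space of $N_F$. This is either $\bP^1$, or $\bP^1\times\bP^1$ with $N_F$ trivial, so $h^2=0$. Thus \eqref{edge} is a combination of tensor products of legs of weight $k$.

We claim that the coefficients are at most $C^k$. Since $Y$ is toric, we can enlarge $\bC^*$ to a two-dimensional torus with finitely many orbits of dimension $\leq 1$. Let $\zeta$ be the new equivariant parameter. Each coefficient is the value at $\zeta=0$ of an equivariant integral over $U$, which is regular there.

This integral is a sum over a bounded number of fixed points. Each term is a product of $O(k)$ factors $((j+j'\zeta)/k)^{\pm 1}$, where $j,j'$ are integers of size $O(k)$, and each $j$ occurs a bounded number of times. For small $c>0$ there are therefore no poles in $0<|\zeta|\leq c/k$. On the circle $|\zeta|=c/k$ each term is at most $C^k$, because $k^k/k!\leq e^k$. The claim follows from the maximum principle.

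At an unstable end, the factor $e(N_F)/(w-\psi)$ in \eqref{edge} is modified. For a free end it becomes $w$. For a marked end it becomes the insertion evaluated at $\psi=-w$, which is controlled by (P2). Where two chains of degrees $k$ and $l$ meet, the two factors are replaced by $e(N_F)/(w+w'')$, and the scalar part of $w+w''$ has modulus at least $1/(kl)$. So the unstable vertices form a convergent potential.

Finally, the sum of the edge degrees $k$ is at most the degree of the curve class. The result now follows from Lemma \ref{glue}.\qed

\section{Invariants relative to a K3 surface}\label{kthree}

In this section we prove tameness for the two pairs from which $X$ will be assembled.

Let $S$ be a projective K3 surface and $N$ a line bundle on it. Consider the theory of $\bP(N\oplus\cO)$ relative to one or both sections, or the corresponding rubber theory. We use two standard facts \cite[Section 1]{MP}, \cite{KL}.
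\begin{itemize}
\item[(K1)] Because of the holomorphic symplectic form, only multiples of the fibre class contribute.
\item[(K2)] For these classes the virtual class is that of the equivariant theory of $\bP^1$, with equivariant parameter $\pm c_1(N)$, multiplied by $e(\mathbb{E}^\vee\otimes T_S)$ for each connected component. In positive genus this factor is a multiple of the point class, since $\lambda_g^2=0$ and $c_1(S)=0$.
\end{itemize}

\subsection{Projective space relative to a quartic}

\begin{prop}\label{quartic}
If $S\subset\bP^3$ is a smooth quartic, the potential of $(\bP^3,S)$ is tame.
\end{prop}

Write $i\colon S\to\bP^3$ for the inclusion, $H$ for the hyperplane class, and $A=H^*(S,\bC)$. For a sequence $b=(b_k)$ in $A$ put
\[E(b)=\exp\Big(\lambda^{-2}\sum_ku_k(b_k)/k\Big),\qquad\text{so that}\qquad u_{-k}(\alpha)E(b)=(\alpha,b_k)E(b).\]
The disconnected relative invariants define a linear functional $\Psi$ on Fock space, such that $\Psi(E(b))$ is the relative partition function. In degree $d$ the total contact order is $4d$. This has two consequences. First, Lemma \ref{glue} shows that if $\Psi$ is tame in some set of the $u_k(\alpha)$, then $\Psi(\exp(\lambda^{-2}G))$ has a tame potential for any convergent $G$ involving only these and external variables. Secondly, we lose nothing by setting the coefficient of $u_1(1)$ equal to $1$.

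\begin{lemma}\label{first}
The functional $\Psi$ is tame in $u_1(1)$ together with all $u_k(\pt)$ and $u_k(H)$.
\end{lemma}

\begin{proof}
Consider the partition function of $\bP^3$ with the insertion
\[\sum_{j\geq 2}t_j\,j!\,\tau_{j-2}(\pt)+\sum_{j\geq 1}s_j\,j!\,\tau_{j-1}(i_*H).\]
Its potential is tame by Proposition \ref{p3}. Degenerate to the normal cone of $S$, and move the insertions to the free section of the new component.

By (K1), (K2) and a dimension count, a connected curve there with no insertion is a single fibre, and contributes $u_1(1)$. Any other contributing curve has genus $0$, and carries either one insertion, or two insertions of class $H$. For $\ell$ contact points of total order $n$, the genus $0$ equivariant invariants of $\bP^1$ relative to $\infty$ are \cite[Section 3]{OP2}
\[\sum_kz^{k+1}\big\langle\tau_k([0])\big\rangle=\frac{z^{n+\ell-1}}{(1+\epsilon z)(2+\epsilon z)\cdots(n+\epsilon z)}.\]
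Put
\begin{gather*}
x(z)=z^{-1}+\sum_{k\geq 1}u_k(\pt)z^k,\qquad y(z)=\sum_{k\geq 1}u_k(H)z^k,\\
m_j=[z^0]\,x^j,\qquad n_j=[z^0]\,x^jy,
\end{gather*}
where $[z^n]$ extracts a coefficient. The degeneration formula then identifies our partition function with
\begin{equation}\label{cap}
\Psi\Big(\exp\lambda^{-2}\Big(u_1(1)+\sum t_jm_j+\sum s_jn_j+q\Big)\Big).
\end{equation}
The term of first order in $\epsilon$, and the curves with two insertions, give
\[
q=\pm16\sum_{j,n\geq 1}s_j\binom{j}{n}\Big(1+\dots+\frac1n\Big)[z^n](x-z^{-1})^{j-n}+2\sum_{j,l,n\geq 1}s_js_l\,n\,[z^n]x^j\cdot[z^{-n}]x^l.
\]
The last sum is obtained by separating the two insertions by a further degeneration. All that matters is that $q$ is convergent.

Let $z(\xi)$ be the inverse of the function $x(z)$ near $\xi=\infty$. The residue theorem gives
\[1+\sum_jm_j\xi^{-j}=-\frac{\xi z'(\xi)}{z(\xi)},\qquad\sum_jn_j\xi^{-j}=-\frac{\xi z'(\xi)}{z(\xi)}\,y(z(\xi)).\]
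So $x$ and $y$ are recovered from $(m_j,n_j)$ by integrating, exponentiating, inverting and composing holomorphic germs. It follows that $u_k(\pt)$ and $u_k(H)$ are polynomials in the $m_j,n_j$, bounded by $C^k$ when $|m_j|,|n_j|\leq\rho^j$.

Hence, for external variables $b_k,b_k'$, the expression
\[G(m,n)=\sum_k\big(b_ku_k(\pt)+b'_ku_k(H)\big)\]
is convergent, and so is $q$ as a function of $(s,m)$. Apply $\exp(-\lambda^{-2}q(s,\lambda^2\partial_t))$ to \eqref{cap}, which removes $q$. Then apply $\exp(\lambda^{-2}G(\lambda^2\partial_t,\lambda^2\partial_s))$, and set $s=t=0$. Both steps are instances of Lemma \ref{glue}, since in degree $d$ the descendants have total weight $O(d)$ by the dimension constraint.
\end{proof}

The remaining variables are reached using linear relations satisfied by $\Psi$. Call $\alpha\in H^2(S,\bC)$ primitive if $\alpha\cdot H=0$. Then $i_*\alpha=0$, so all invariants of $(\bP^3,S)$ with an insertion $\tau_{j-1}(i_*\alpha)$ vanish. Degenerate the pair to the normal cone of $S$. The insertion is supported on the relative divisor of the new component, and so gives a rubber integral \cite[Section 1.5]{MP}. By (K2) only genus $0$ contributes. With $\ell$ contact points we obtain the integral of $\psi^{j-1}$ over $\Mbar_{0,\ell+1}$, which is $1$ if $\ell=j+1$ and $0$ otherwise. Therefore, for primitive $\alpha$ and $j\geq 1$,
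\begin{equation}\label{ward}
\Psi\circ G_j(\alpha)=0,\qquad G_j(\alpha)=[z^0]\Big(\sum_{k\neq 0}u_k(\pt)z^k\Big)^j\sum_{k\neq 0}u_k(\alpha)z^k.
\end{equation}

\begin{lemma}\label{remove}
Let the classes $b_k$ be primitive, and let $c_k\in H^0(S)=\bC$ with $c_1=1$. There is a convergent series $q$ in the $b_k$, the $c_k$ with $k\geq 2$, and the $u_k(\pt)$, such that
\[\Psi\big(f\,E(c)\,E(b)\big)=\Psi\big(f\,E(c)\exp(\lambda^{-2}q)\big)\]
for every series $f$ in the $u_k(\pt)$ and $u_k(H)$.
\end{lemma}

\begin{proof}
On these states the first sum in \eqref{ward} acts as multiplication by
\[x(z)=\sum_{k\geq 1}c_kz^{-k}+\sum_{k\geq 1}u_k(\pt)z^k.\]
Let $p(z)\in z^{-1}\bC[z^{-1}]$. Working order by order in $x(z)-z^{-1}$, we find unique coefficients $\varphi_j$ such that
\[\sum_{j\geq 1}\varphi_j\,x(z)^j=p(z)+\text{const}+(Kp)(z),\]
where $Kp$ involves only positive powers of $z$. Put
\[b(z)=\sum b_kz^{-k},\qquad\tilde b(z)=\sum b_kz^{-k}/k,\qquad q=-\tfrac12[z^0]\,(K\tilde b,b).\]
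The $\varphi_j$ can be absorbed into $f$. So \eqref{ward} implies, for every $f$ and every $\sigma$, that
\[\Psi\Big(\Big(\sum_ku_k(b_k)/k-2\sigma q\Big)f\,E(c)\,E(\sigma b)\Big)=0.\]
It follows that $\Psi\big(fE(c)E(\sigma b)\exp(\lambda^{-2}(1-\sigma^2)q)\big)$ is independent of $\sigma$, which is the required identity.

To prove convergence, suppose that $|u_k(\pt)|\leq\rho^k$, and that $|c_k|\leq\rho^k$ for $k\geq 2$, with $\rho$ small. Then
\[\kappa(z,w)=\log\frac{x(z)-x(w)}{z^{-1}-w^{-1}}\]
is holomorphic and $O(\rho)$ for $z,w$ in the annulus $\frac12<|\cdot|<2$. If $\frac12<|w|<1$, the curve $x(\{|z|=1\})$ has winding number zero about $x(w)$. So $\oint x(z)^j\,d_z\log(x(z)-x(w))=0$ for all $j\geq 0$. This gives
\[(Kp)(w)=-\frac{1}{2\pi i}\oint_{|z|=1}(p+Kp)(z)\,\partial_z\kappa(z,w)\,dz.\]
The Neumann series for this equation converges uniformly. The coefficient of $z^l$ in $K(z^{-k})$ is therefore bounded on the polydisc, independently of $k$ and $l$.
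\end{proof}

\begin{proof}[Proof of Proposition \ref{quartic}]
Equip $A$ with the Mukai pairing, and let $H^\perp\subset A$ be the orthogonal complement of $H$. Put $u'_k(\alpha)=k^{j}u_k(\alpha)$ for $\alpha\in H^{2j}(S)$, and let $\mathfrak{so}(H^\perp)$ act diagonally on the $u'_k$. For primitive $\alpha$, the operator $G_1(\alpha)$ is the derivation $u_k(\alpha')\mapsto k\,u_k(\alpha\alpha')$. So it is the action of the element $e_\alpha=\alpha\cup(-)$.

By \eqref{ward} the functional $\Psi$ is killed by $e_\alpha$. It is also killed by the grading element, because the virtual dimension equals the number of contact points. When $\alpha^2\neq 0$ these two elements belong to an $\mathfrak{sl}_2$-triple. Each graded piece of Fock space is finite-dimensional, so $\Psi$ is killed by the whole triple. The triples generate $\mathfrak{so}(H^\perp)$. Hence $\Psi$ is invariant under the complex group $SO(H^\perp)$.

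By Lemmas \ref{first} and \ref{remove}, with $c_k=0$ for $k\geq 2$, the functional $\Psi$ is tame in all the $u_k(\alpha)$ with $\alpha\in H^2(S,\bC)$. Some element of $SO(H^\perp)$ carries a hyperbolic plane of primitive classes to the span of $1$ and $\pt$. So $\Psi$ is tame in the $u_k(1)$, $u_k(H)$ and $u_k(\pt)$. A second application of Lemma \ref{remove} adds the primitive classes.
\end{proof}

\subsection{The blown-up tube}

For a smooth curve $\cC\subset S$, let $T(S,\cC,N)$ be the blow-up of $\bP(N\oplus\cO)$ along the copy of $\cC$ in one section, taken relative to the strict transforms of both sections.

\begin{prop}\label{tube}
If $\cC$ is rational, the potential of $T(S,\cC,N)$ is tame.
\end{prop}

\begin{proof}
We localise with respect to the fibrewise $\bC^*$ action. Besides the two sections there is one fixed curve $\cC_+\cong\cC$, formed by the nodes of the reducible fibres. Its normal bundle has weights $(1,-1)$ and total degree $\cC^2=-2$.

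By (K1), each connected component of a contributing rubber map lies over a point of $S$. So a connected contributing curve lies either over a point of $S$, or over $\cC$, and the second case holds if $\ell\leq 1$. The virtual class has dimension $\ell$. Its push-forward to $S^\ell$ is therefore a multiple of $[\cC^\ell]$, plus a multiple of the diagonal if $\ell=2$. The latter can be computed away from $\cC$, and gives the trivial cylinders.

To find the multiple of $[\cC^\ell]$, insert at every contact point a class $\alpha\in H^2(S,\bC)$ with $\alpha\cdot\cC=1$ and $\alpha^2=0$. Since $\alpha^2=0$, no edge can run from one section to the other, and each rubber component has exactly one outer contact point. Each edge from such a component to $\cC_+$ contributes a class supported on $\cC$. For degree reasons there is exactly one such edge, and by (K2) the component has genus $0$. So all rubber components are trivial cylinders, and the rubber is absent by stability.

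What remains is the local curve $\cC_+$ with insertions $\omega/(\pm 1/k-\psi)$, multiplied by edge factors of size at most $C^k$, together with convergent unstable terms. This is tame by Proposition \ref{opp}(i).
\end{proof}

\section{The Calabi-Yau threefolds}\label{cy}

In this section we assemble $X$ from the pieces above and prove Theorem \ref{growth}. We call a projective pair $(Y,D)$ tame if its potential in nonzero curve classes, with no interior insertions, is tame. This property is invariant under projective deformation.

\subsection{Operations on tame pairs}

In each degeneration used below, the rational cohomology $H^2$ of the total space surjects onto that of the smooth fibre. So the degeneration formula computes the invariants of individual curve classes.

\begin{lemma}\label{ops}
A pair $(Y,D)$ of dimension three is tame in either of the following situations.
\begin{itemize}
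\item[(i)] It has a projective semistable degeneration to two tame pairs glued along a K3 surface.
\item[(ii)] It specialises projectively to a pair with ordinary double points away from $D$, which has a tame projective small resolution $(Y',D)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A relatively ample class bounds the degrees on the two components, and hence the contact orders, by a multiple of the degree on $Y$. So Lemma \ref{glue} applies.

(ii) We recall the argument of Li and Ruan \cite{LR}, which is unaffected by $D$. Let $\tilde Y$ be the blow-up of the double points, with exceptional quadric surfaces $E_i$. Both $Y$ and $Y'$ degenerate to $\tilde Y$ with a cap attached along each $E_i$. The caps are a quadric threefold and $\bP(\cO(-1)^{\oplus 2}\oplus\cO)$ respectively, and in both cases $-K=3E_i$. A connected curve in a cap with $\ell$ contact points of total order $n>0$ has virtual dimension $2n+\ell>2\ell$, so it does not contribute.

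Hence an invariant of $Y$ in a class $\beta\neq 0$ is a sum of invariants of $Y'$. The classes which occur come from effective classes on $\tilde Y$ lying over $\beta$ and orthogonal to all $E_i$. There is an ample class on $\tilde Y$ which differs from a pull-back by a combination of the $E_i$. These classes therefore have degree at most $C\deg\beta$, and there are polynomially many of them.
\end{proof}

Let $(Y,D)$ be tame, let $S$ be a K3 component of $D$ with normal bundle $N$, and let $\cC\subset S$ be a smooth curve. We take $\Bl_\cC Y$ relative to the strict transform of $D$. Lemma \ref{ops} has two consequences.
\begin{itemize}
\item[(B1)] If $T(S,\cC,N)$ is tame then so is $\Bl_\cC Y$, by degeneration to the normal cone of $S$.
\item[(B2)] Suppose that $(Y,D,\cC)$ deforms so that $\cC$ becomes a nodal curve with smooth components, while $Y$ and $D$ stay smooth. If the pair obtained by blowing up the components in turn is tame, then so is $\Bl_\cC Y$.
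\end{itemize}
For (B2), note that the blow-up of the nodal curve has one ordinary double point over each node, away from the strict transform of $S$. The iterated blow-up is a small resolution of it. By (B1) and Proposition \ref{tube}, the hypothesis of (B2) holds whenever the components are rational.

\begin{prop}\label{X}
The potential of $X$ is tame.
\end{prop}

\begin{proof}
We first show that a smooth quartic threefold $Y_4$, relative to a smooth hyperplane section, is tame. It specialises to the determinant of a general $4\times4$ matrix $M(x)$ of linear forms, which has $20$ ordinary double points. A small resolution is
\[\{(x,y)\in\bP^4\times\bP^3:M(x)y=0\}.\]
Write $M(x)y=M'(y)x$, with $M'$ a $4\times5$ matrix. The resolution is the blow-up of $\bP^3$ along the curve $\cC$ of degree $10$ on which $M'$ drops rank. A general hyperplane section is the strict transform of a quartic surface containing $\cC$.

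Now specialise $M'$ to the bidiagonal matrix whose $i$th row has general linear forms $l_i,m_i$ in columns $i$ and $i+1$. The maximal minors are the products $l_1\cdots l_j\,m_{j+1}\cdots m_4$. They cut out the ten lines $l_i=m_j=0$ with $i\leq j$, no three of which are concurrent. The family of curves is flat, by the Hilbert-Burch resolution. A general combination of the minors defines a smooth surface: this holds off the curve by Bertini's theorem, along its smooth part by a dimension count, and at the nodes because these are planar. So $\Bl_\cC\bP^3$ is tame by Proposition \ref{quartic} and (B2), and $Y_4$ is tame by Lemma \ref{ops}(ii).

Next let $\cC$ be a smooth plane section of a quartic surface $S$. The pair $(S,\cC)$ deforms to a smooth quartic with a plane section consisting of four general lines. Applying (B2) to $\bP(\cO(n)\oplus\cO)$, whose operator is the identity, shows that $T(S,\cC,\cO(n))$ is tame for all $n$. A smooth curve $\cC\in|\cO_S(r)|$ specialises to a union of $r$ general plane sections. By (B1) and (B2), the blow-ups of $\bP^3$ and of $Y_4$ along such a curve are tame.

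Finally, with $f_j$ a general form of degree $j$, consider the three families over the $s$-line
\[x_0f_4=sf_5,\qquad x_0x_1-sf_2=f_4=0,\qquad(w-f_4)(w+f_4)=sf_8.\]
Their general fibres are the three types of $X$. The special fibres are $\bP^3\cup Y_4$, $Y_4\cup Y_4$ and $\bP^3\cup\bP^3$, glued along a quartic surface $S$. Blowing up the total space along one component makes the family semistable near $s=0$. It replaces that component by its blow-up along a smooth curve in $|\cO_S(r)|$, with $r=5,2,8$ respectively. The result follows from Lemma \ref{ops}(i).
\end{proof}

\subsection{Proof of Theorem \ref{growth}}

Put
\[\Phi_d(\lambda)=\sum_{g\geq 0}N_{g,d}\lambda^{2g},\qquad r_d(\lambda)=\sum_{g\geq 1}n_{g,d}\Big(2\sin\frac\lambda2\Big)^{2g-2}.\]
M\"obius inversion of \eqref{gv} gives
\[n_{0,d}\,\cS(i\lambda)^{-2}+\lambda^2r_d(\lambda)=\sum_{k\mid d}\frac{\mu(k)}{k^3}\,\Phi_{d/k}(k\lambda).\]
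By Proposition \ref{X}, the right-hand side is at most $\exp(Cd(1+d|\lambda|))$ on $\Xi$. Setting $\lambda=0$ gives $|n_{0,d}|\leq C^d$. Since $|\cS|\geq 1$ on $\Xi$, a bound of the same form holds there for $\lambda^2r_d(\lambda)$.

By \cite{DIW} the function $r_d$ is a trigonometric polynomial, and so is entire of exponential type. Apply the Phragm\'en-Lindel\"of principle in the four quadrants bounded by $\Xi$, and then the maximum principle on the disc $|\lambda|\leq 1/d$. This gives
\begin{equation}\label{entire}
|r_d(\lambda)|\leq\exp\big(Cd+Cd^2|\lambda|\big)\qquad\text{for all }\lambda\in\bC.
\end{equation}
Every $y\in\bC$ can be written as $2\sin(\lambda/2)$ with $|\lambda|\leq C|y|$. Hence the polynomial $\sum_{g\geq 1}n_{g,d}\,y^{2g}$ is bounded by $\exp(Cd+Cd^2|y|)$. Cauchy's estimate on the circle $|y|=g/d^2$ completes the proof.\qed

\section{The Borel transform}\label{borel}

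In this section we prove Theorem \ref{main} and Corollary \ref{jump}. Put $y=\Im v$ and $Q=e^{2\pi iv}$. Using \eqref{gv}, we split $F_g$ into the part $F_g^{+}$ coming from the $n_{h,d}$ with $h\geq 1$, the part coming from the $n_{0,d}$, and the constant term $N_{g,0}$.

\subsection{Curves of positive genus}

By \eqref{entire}, the coefficient of $\lambda^{2g-2}$ in $r_d$ is at most $C^{g+d}d^{4g-4}/(2g-2)!$. Collecting the terms of \eqref{gv} with $kd=n$ gives
\[|F_g^+(v)|\leq\frac{C^g}{(2g-2)!}\sum_{n\geq 1}C^n\,n^{4g-4}e^{-2\pi ny}.\]
We have $n^{4g-4}e^{-\pi ny}\leq(4g-4)!/(\pi y)^{4g-4}$, and $\sum_nC^ne^{-\pi ny}\leq 1$ for large $y$. Therefore
\[|F^+_g(v)|\leq C^g\,(2g-2)!\;y^{4-4g}.\]
So this part of $\cB$ is holomorphic in a disc $|\xi|<cy^2$, with $c$ independent of $v$.

\subsection{Rational curves and constant maps}

For $d\geq 1$, the coefficient of $n_{0,d}$ in $\cF$ is the conifold series
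\begin{equation}\label{coni}
\sum_{g\geq 2}\frac{B_{2g}\Li_{3-2g}(Q^d)}{2g\,(2g-2)!}(2\pi it)^{2g-2}=\sum_{g\geq 2}\ \sum_{n\in\bZ}\frac{B_{2g}}{2g(2g-2)}\bigg(\frac{2\pi it}{Z(d,n)}\bigg)^{2g-2}.
\end{equation}
By \cite{FP} the constant maps give
\[N_{g,0}=\frac{(-1)^g\chi(X)\,|B_{2g}B_{2g-2}|}{4g\,(2g-2)\,(2g-2)!}.\]
Their contribution is thus $-\chi(X)$ times the right-hand side of \eqref{coni}, with $d=0$ and the inner sum restricted to $n\geq 1$.

We now use $B_{2g}=2(-1)^{g-1}(2g)!\,\zeta(2g)/(2\pi)^{2g}$, as in \cite{PS}. The Borel transform of \eqref{coni} becomes
\[
\cB_d(\xi)=\frac{1}{4\pi^2\xi}\sum_n\sum_{k\geq 1}\frac{1}{k^2}\bigg(\Big(1-\frac{\xi}{kZ(d,n)}\Big)^{-2}+\Big(1+\frac{\xi}{kZ(d,n)}\Big)^{-2}-2\bigg).
\]
We define $\cB_0$ by the same formula with $n\geq 1$. The terms are $O(k^{-4}|Z(d,n)|^{-2})$, locally uniformly in $\xi$. So each $\cB_d$ is meromorphic on $\bC$.

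To sum over $d$ we use the left-hand side of \eqref{coni} instead. Expanding the polylogarithm gives
\[|\cB_d(\xi)|\leq\sum_{k\geq 1}e^{2k|\xi|-2\pi kdy}\qquad\text{for }|\xi|<\pi dy.\]
Since $|n_{0,d}|\leq C^d$, it follows for large $y$ that all $F_g(v)$ converge, and that
\[-\chi(X)\,\cB_0+\sum_{d\geq 1}n_{0,d}\,\cB_d\]
converges locally uniformly to a meromorphic function on $\bC$.

The map $Z\colon\Gamma\to\bC$ is injective with discrete image. Collecting the terms which are singular at $Z(\gamma)$ gives
\[\frac{\DT(\gamma)}{4\pi^2}\cdot\frac{Z(\gamma)^2}{\xi\,(\xi-Z(\gamma))^2},\]
whose principal part is \eqref{pole}. This completes the proof of Theorem \ref{main}.

\subsection{The jumps}

By \eqref{pole} we have
\[2\pi i\cdot\operatorname{Res}_{\xi=Z(\gamma)}\big(e^{-\xi/t}\cB(v,\xi)\big)=\frac{\DT(\gamma)}{2\pi i}\Big(1+\frac{Z(\gamma)}{t}\Big)e^{-Z(\gamma)/t}.\]
Apply the residue theorem to $\Delta_R$. For $t\in\Delta$ we have $|e^{-\xi/t}|\leq e^{-R\cos\theta/|t|}$ on the circular arc of its boundary. This proves Corollary \ref{jump}.

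\end{document}
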